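\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\coh}{H}

\def\bC{{\mathbb{C}}}
\def\bR{{\mathbb{R}}}
\def\bQ{{\mathbb{Q}}}
\def\bZ{{\mathbb{Z}}}
\def\bF{{\mathbb{F}}}
\def\bH{{\mathbb{H}}}
\def\bP{{\mathbb{P}}}
\def\kk{{\mathbf{k}}}
\def\KK{{\mathbf{K}}}
\def\sB{{\mathscr{B}}}
\def\sD{{\mathscr{D}}}
\def\sP{{\mathscr{P}}}
\def\sV{{\mathscr{V}}}
\def\hh{{\widehat{h}}}

\begin{document}

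\title[Elementwise and global regularization]{On elementwise and global regularization in the Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a finitely generated group of birational transformations of a surface is conjugate to a group of automorphisms of a projective surface as soon as each of its cyclic subgroups is. This answers a question of Lonjou--Urech, over algebraically closed fields of any characteristic. If the group contains loxodromic elements, it is enough to test those. As an application, we extend the Salem number criterion of Blanc--Cantat to finitely generated groups. We study the wall cocycle of the blow-up complex one orbit of hyperplanes at a time, as Zhao did for higher-rank lattices, and our main tools are ping-pong arguments on curves and with canonical heights.
\end{abstract}

\maketitle

\section{Introduction}

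\subsection{Locally elliptic actions}
If a finitely generated group acts on a tree and each of its elements has a fixed point, then the whole group has a fixed point~\cite{Serre}. The same holds for finite-dimensional CAT(0) cube complexes, by an argument of Sageev~\cite{Sageev}. It fails in infinite dimension, where even Burnside groups can have unbounded orbits~\cite{Osajda}.

This paper deals with an infinite-dimensional instance of the problem coming from algebraic geometry. Lonjou--Urech~\cite{LonjouUrech} made the group $\Bir(S)$ of birational transformations of a surface act on a CAT(0) cube complex, the \emph{blow-up complex}. Its vertices are the smooth projective models of $S$, and a subgroup fixes a vertex exactly when it acts by automorphisms on the corresponding model.

\subsection{Regularizability}
We work over an algebraically closed field $\kk$ of arbitrary characteristic, and $S$ denotes a projective surface over $\kk$. Background on $\Bir(S)$ can be found in \cite{BlancCantat,CantatTits,CantatSurvey}.

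A subgroup $G<\Bir(S)$ is \emph{projectively regularizable} if some birational map conjugates it to a group of automorphisms of a projective surface. By equivariant resolution, that surface can be taken smooth. An element is projectively regularizable if the group it generates is. The dynamical degree of $f$ is $\lambda(f)=\lim \deg(f^n)^{1/n}$, and $f$ is \emph{loxodromic} if $\lambda(f)>1$.

Lonjou--Urech~\cite{LonjouUrech} (see also \cite{GLU}) asked whether a finitely generated group is projectively regularizable when all its elements are. Two cases are known. Genevois--Lonjou--Urech~\cite{GLU} gave a positive answer over finite fields, where a surface has only finitely many points of each degree. Lonjou--Przytycki--Urech~\cite{LPU}, completing work of Cantat~\cite{CantatTits}, proved that a finitely generated subgroup of $\Bir(\bP^2)$ has bounded degree if each of its cyclic subgroups has. This essentially settles the question for groups without loxodromic elements. The remaining case is that of groups containing loxodromic elements, for instance over $\bC$.

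In another direction, some groups are regularizable for purely group-theoretic reasons. This is so for groups with property FW~\cite{CantatCornulier,LonjouUrech} and, by a recent theorem of Zhao~\cite{Zhao}, for irreducible higher-rank lattices acting on complex surfaces. We consider arbitrary finitely generated groups.

\subsection{Main results}

\begin{mainthm}\label{mainthm:regularization}
Let $G<\Bir(S)$ be a finitely generated group. If every element of $G$ is projectively regularizable, then $G$ is projectively regularizable.
\end{mainthm}

In the presence of loxodromic elements a weaker hypothesis suffices.

\begin{mainthm}\label{mainthm:loxodromic}
Let $G<\Bir(S)$ be a finitely generated group containing a loxodromic element. If every loxodromic element of $G$ is projectively regularizable, then $G$ is projectively regularizable.
\end{mainthm}

The dynamical degree of a loxodromic element is a Pisot or a Salem number~\cite{DillerFavre}; here reciprocal quadratic integers count as Pisot numbers. Blanc--Cantat~\cite[Theorem~A]{BlancCantat} proved that $f$ is projectively regularizable if $\lambda(f)$ is a Salem number. Together with Theorem~\ref{mainthm:loxodromic}, this immediately gives:

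\begin{mainthm}\label{mainthm:Salem}
Let $G<\Bir(S)$ be a finitely generated group containing a loxodromic element. If $\lambda(g)$ is a Salem number for every loxodromic $g\in G$, then $G$ is projectively regularizable.
\end{mainthm}

Our main source of non-regularizable elements is the following statement about two automorphisms.

\begin{mainthm}\label{mainthm:two-automorphisms}
Assume that $S$ is rational. Let $g,g'\in\Bir(S)$ be loxodromic elements acting as automorphisms on smooth projective models $X$ and $X'$ respectively. Let $E\subset X'$ be an irreducible curve which is contracted to a point of $X$. Assume that the valuation defined by $E$ is periodic neither for $g$ nor for $g'$. Then, for some $n,m\in\bZ$, the element $g'^{\,m}g^n$ is loxodromic and is not projectively regularizable.
\end{mainthm}

We take from \cite{Zhao} the decomposition of the wall cocycle into orbits. Following Cornulier~\cite{CornulierFW}, Zhao places the obstruction to a fixed vertex in finitely many groups $\coh^1(G,\bF_2[G/H])$, where $H$ is the stabilizer of a hyperplane. Property FW can then be avoided, since only the subgroups $H$ that actually occur need to be treated. On a ruled surface, $H$ fixes a point of the base curve. For a lattice acting faithfully on the base, $H$ is therefore solvable, and Borel--Serre duality kills the cohomology group.

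For an arbitrary finitely generated group there is no duality, and these cohomology groups need not vanish. We show instead that a non-zero obstruction is detected by a cyclic subgroup. When the hyperplanes lie over the points of a curve, as in \cite{Zhao}, this comes from ping-pong on that curve (\S\ref{sec:curves}). When they spread over the surface, it comes from ping-pong with canonical heights (\S\ref{sec:heights}). The finiteness of the number of orbits prevents them from escaping into towers of infinitely near points (\S\ref{sec:loxodromic}). We do not address the analogous questions in higher dimension or for quasi-projective models.

\section{Actions on the blow-up complex}\label{sec:blowup}

\subsection{Models, points and curves}
A \emph{model} is a smooth projective surface with a birational map to $S$, up to isomorphism over $S$. We identify a closed point of a model with its local ring in $\kk(S)$. Curves are irreducible, and we identify a curve of a model with its valuation on $\kk(S)$. Let $\sP$ be the set of all points, and $\sV$ the set of all curves, of all models.

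With these conventions, the intersection $X\cap X'$ of two models is the open set on which the natural map $X\dashrightarrow X'$ is a local isomorphism. All but finitely many curves of $X$ are curves of $X'$. If $w\in\sV$ is not a curve of $X$, then its center on $X$ is a point. The group $\Bir(S)$ acts on $\sP$, on $\sV$ and on the set of models, and $gX=X$ means that $g$ is an automorphism of $X$.

For $y,y'\in\sP$, write $y\le y'$ if the local ring $y'$ dominates $y$. By the factorization theorem of Zariski and Abhyankar~\cite{Abhyankar}, this means that $y'$ is equal or infinitely near to $y$. The \emph{bubble space} of $X$ is
\[
\sB(X):=\{y\in\sP : y\ge x \text{ for some } x\in X\}.
\]
It is upward closed, and $g\sB(X)=\sB(gX)$. For $y\in\sB(X)$, the points of $\sB(X)$ strictly below $y$ form a finite chain, whose cardinality is the \emph{depth} of $y$ over $X$. The set $\sB(X)\setminus\sB(X')$ is the finite set of base points of $X\dashrightarrow X'$, including the infinitely near ones.

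The combinatorial distance between $X$ and $X'$ in the blow-up complex is $\#(\sB(X)\triangle\sB(X'))$. Gerasimov's fixed point theorem~\cite{Gerasimov} thus yields:

\begin{thm}[Lonjou--Urech~\cite{LonjouUrech}]\label{thm:bounded}
Let $X$ be a model. A subgroup $G<\Bir(S)$ is projectively regularizable if and only if $\#(\sB(X)\triangle\sB(gX))$ is bounded independently of $g\in G$.
\end{thm}

We will recognize non-regularizable elements by the following variants of the persistent base points of Blanc--D\'eserti~\cite{BlancDeserti}.

\begin{lem}\label{lem:obstructions}
An element $h\in\Bir(S)$ is not projectively regularizable in each of the following cases.
\begin{enumerate}
\item There exists $y\in\sP$ with $hy>y$.
\item There exist $w\in\sV$ and a model $X$ such that, for every $j\ge1$, $h^{-j}w$ is a curve of $X$ and $h^jw$ is not.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $hY=Y$ for a model $Y$. In case (1), the points $h^jy$, $j\ge0$, are distinct and lie in the bubble space of a model containing $y$. Hence some $h^jy$ lies in $\sB(Y)$. Since $h$ preserves the depth over $Y$, this contradicts $h^{j+1}y>h^jy$.

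In case (2), the orbit of $w$ is infinite. Either all of its elements are curves of $Y$, or none is. This is impossible, because $X$ and $Y$ have the same curves up to a finite set.
\end{proof}

\subsection{The wall cocycle}\label{subsec:cocycle}
This subsection follows \cite[\S~3]{Zhao}. Let $G<\Bir(S)$ be finitely generated and let $X$ be a model. We view finite subsets of $\sP$ as elements of $\bF_2[\sP]$ and put
\[
c(g):=\sB(X)\triangle\sB(gX),\qquad\text{so that}\qquad c(gh)=c(g)+gc(h).
\]
Let $\Omega_1,\cdots,\Omega_s\subset\sP$ be the $G$-orbits which meet $c(g)$ for some $g$ in a fixed finite symmetric generating set. The cocycle relation gives
\begin{equation}\label{eq:finitely-many-orbits}
c(g)\subset\Omega_1\cup\cdots\cup\Omega_s\qquad\text{for every } g\in G.
\end{equation}
Hence $c$ is the sum of the cocycles $c_i(g):=c(g)\cap\Omega_i$, with values in the permutation modules $\bF_2[\Omega_i]$.

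Call an orbit $\Omega$ \emph{essential} if $\Omega\cap\sB(X)$ and $\Omega\setminus\sB(X)$ are both infinite. This does not depend on $X$. If $\Omega_i$ is not essential, then $c_i$ is the coboundary of a finite set, so $\#c_i$ is bounded. Theorem~\ref{thm:bounded} now gives:

\begin{lem}\label{lem:essential}
If $G$ is not projectively regularizable, then one of the orbits $\Omega_i$ is essential.
\end{lem}

\section{Actions on curves}\label{sec:curves}

\subsection{Ping-pong on a curve}
Let $C$ be a smooth projective curve. The group $\Aut(C)$ is linear or virtually abelian, so each of its infinite finitely generated subgroups contains an element of infinite order. Such an element is a translation of an elliptic curve, or a unipotent element of $\PGL(2,\kk)$ in characteristic zero, or a semisimple element of $\PGL(2,\kk)$ whose multiplier is not a root of unity. It has at most two periodic points, and these are fixed.

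\begin{lem}\label{lem:curve}
Let $\gamma,\gamma'\in\Aut(C)$ have infinite order. Let $z\in C$ be non-periodic for $\gamma$, let $z'\in C$ be non-periodic for $\gamma'$, and let $\Sigma\subset C$ be finite. For every $n_0$ there exist integers $n,m$ with $|n|,|m|\ge n_0$ such that, for $\alpha=\gamma^n$ and $\beta=\gamma'^{\,m}$, the two sequences
\[
\alpha z,\ \beta\alpha z,\ \alpha\beta\alpha z,\ \cdots
\qquad\text{and}\qquad
\beta^{-1}z',\ \alpha^{-1}\beta^{-1}z',\ \beta^{-1}\alpha^{-1}\beta^{-1}z',\ \cdots
\]
avoid $\Sigma$.
\end{lem}
\begin{proof}
Assume first that $C$ has genus one, or that $\gamma,\gamma'$ are unipotent with the same fixed point. Then $\gamma,\gamma'$ are translations, by non-torsion elements $\tau,\tau'$, of an abelian group $A\subset C$ containing $z$ and $z'$. Choose a homomorphism $\ell:A\to\bQ$ which vanishes on neither $\tau$ nor $\tau'$. Choose $n,m$ such that $n\ell(\tau)$ and $m\ell(\tau')$ are large and positive. Then the values of $\ell$ on the first sequence are larger, and those on the second are smaller, than all its values on $\Sigma\cap A$.

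In the remaining cases $C=\bP^1$. The statement is symmetric under the exchange of $(\gamma,z)$ and $(\gamma',z')$. So we may assume that $\gamma$ is semisimple, or that $\gamma,\gamma'$ are unipotent with distinct fixed points. All the data, including the fixed points, are defined over a finitely generated field. If $\gamma$ is semisimple, embed this field in a local field in which the multiplier of $\gamma$ has absolute value different from $1$; see \cite[Lem.~4.1]{Tits}. If $\gamma$ is unipotent, embed it in $\bC$. In both cases $\gamma$ has fixed points $p^+,p^-$, equal in the unipotent case, such that $\gamma^{\pm n}\to p^\pm$ locally uniformly outside $p^\mp$ as $n\to+\infty$.

Put $\Sigma^*:=\Sigma\cup\{p^+,p^-\}$. The equality $\gamma'^{\,m}p^+=p^-$ holds for at most one $m$. Indeed, otherwise $\gamma'$ fixes $p^+$ and $p^+=p^-$, which we have excluded. So we can fix $m\ge n_0$ with
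\[
\beta p^+\ne p^-,\qquad \beta^{-1}z'\notin\Sigma^*.
\]
Choose punctured neighborhoods $W^\pm$ of $p^\pm$ so small that $W^\pm$ and $\beta^{\pm1}W^\pm$ avoid $\Sigma^*$, and that the closure of $\beta^{\pm1}W^\pm$ does not contain $p^\mp$. For $n$ large,
\[
\alpha\big(\{z\}\cup\beta W^+\big)\subset W^+,\qquad
\alpha^{-1}\big(\{\beta^{-1}z'\}\cup\beta^{-1}W^-\big)\subset W^-.
\]
The punctures are not hit because $\alpha$ fixes them. The lemma follows.
\end{proof}

\subsection{Cohomology classes over a curve}
Two sets are \emph{commensurate} if their symmetric difference is finite. The next proposition resembles the vanishing theorem of \cite{Zhao}. It concerns the same kind of modules, namely $\bF_2[G/H]$ where $H$ fixes a point of a curve, and it is close to the results of \cite{LPU} on restricted products.

\begin{prop}\label{prop:over-a-curve}
Let $G$ be a finitely generated group acting on $C$ by automorphisms. Let $\Omega$ be a transitive $G$-set, and let $\pi:\Omega\to C$ be an equivariant map with infinite image. Let $B\subset\Omega$, and assume that every $g\in G$ preserves a subset $B_g\subset\Omega$ commensurate to $B$. Then $B$ or $\Omega\setminus B$ is finite.
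\end{prop}
\begin{proof}
Suppose that both are infinite. Note that $gB$ is commensurate to $B$ for every $g$. If $\pi(B)$ were finite, then $B$ would meet one fiber of $\pi$ in an infinite set. It would then meet every non-empty fiber in an infinite set, which is absurd. So $\pi(B)$ is infinite, and likewise $\pi(\Omega\setminus B)$.

Choose $g\in G$ of infinite order on $C$. There are $y_1\in B_g$ and $y\in\Omega\setminus B_g$ whose images in $C$ are not $g$-periodic. Choose $u\in G$ with $uy_1=y$, and put $g':=ugu^{-1}$ and $B':=uB_g$. Then $g'$ preserves $B'$, we have $y\in B'\setminus B_g$, and $\pi(y)$ is periodic neither for $g$ nor for $g'$.

Apply Lemma~\ref{lem:curve} with $z=z'=\pi(y)$ and $\Sigma=\pi(B_g\triangle B')$, and put $h:=g'^{\,m}g^n$. The sets $B_g$ and $B'$ agree outside $\pi^{-1}(\Sigma)$. By induction, the points $g^ny,\ g'^{\,m}g^ny,\cdots$ lie in neither of them, while the points $g'^{\,-m}y,\ g^{-n}g'^{\,-m}y,\cdots$ lie in both. Thus $h^jy\notin B_g$ and $h^{-j}y\in B_g$ for all $j\ge1$. In particular the $h$-orbit of $y$ is infinite. As it is contained in $B_h$ or disjoint from $B_h$, the set $B_h\triangle B_g$ is infinite, a contradiction.
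\end{proof}

\section{Non-regularizability via heights}\label{sec:heights}

In this section $S$ is rational, so that linear and numerical equivalence coincide on every model.

\subsection{Loxodromic automorphisms}\label{subsec:loxodromic}
The group $\Bir(S)$ acts by isometries on a hyperbolic space $\bH$, built from the N\'eron--Severi groups of all models. An element is loxodromic exactly when it acts as a loxodromic isometry; see \cite{BlancCantat,CantatTits}. We use two standard facts about such isometries. First, if $g,g'$ are loxodromic with no common fixed point in $\partial\bH$, then $g'^{\,m}g^n$ is loxodromic for $|n|,|m|$ large. Second, if $f$ is loxodromic with attracting and repelling points $\omega^+,\omega^-$, and if $b\omega^+\neq\omega^-$, then $bf^n$ is loxodromic for $n$ large. The equalities $a\omega^+=\omega^-$ and $a^2\omega^+=\omega^-$ cannot both hold, so we get:

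\begin{lem}\label{lem:make-loxodromic}
Let $a,f\in\Bir(S)$ with $f$ loxodromic. There exists $b\in\{a,a^2\}$ such that $bf^n$ is loxodromic for all large $n$.
\end{lem}

Let $g$ be a loxodromic automorphism of a model $X$, and put $\lambda:=\lambda(g)$. By the Hodge index theorem, $\lambda$ and $\lambda^{-1}$ are simple eigenvalues of $g^*$ on $\Pic(X)\otimes\bR$, and the other eigenvalues have modulus one. There are nef classes $\theta^+,\theta^-$ with
\[
g^*\theta^\pm=\lambda^{\pm1}\theta^\pm,\qquad (\theta^\pm)^2=0,\qquad \theta^+\cdot\theta^->0.
\]
They represent the two fixed points of $g$ in $\partial\bH$. The next lemma is well known, see \cite{CantatMilnor,Kawaguchi}. We recall the proof, which is valid in any characteristic.

\begin{lem}\label{lem:periodic-curves}
\begin{enumerate}
\item There are finitely many $g$-periodic curves in $X$. A curve $D\subset X$ satisfies $\theta^+\cdot D=\theta^-\cdot D=0$ if it is periodic. Otherwise both numbers are positive.
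\item The class $\theta^++\theta^-$ is the sum of an ample $\bR$-divisor and of an effective $\bR$-divisor supported on periodic curves.
\item There is a $g$-invariant model $X_0$ on which no curve $D$ with $K_{X_0}\cdot D<0$ is periodic.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\lambda$ is an algebraic unit, $\lambda^{-1}$ must be one of its Galois conjugates. Hence the two eigenlines are Galois conjugate, and $\theta^+\cdot D=0$ if and only if $\theta^-\cdot D=0$. These equalities hold if $D$ is periodic. The class $\Delta:=\theta^++\theta^-$ is nef and big, so $\Delta=A+N$ with $A$ ample and $N$ effective. The curves orthogonal to $\Delta$ are components of $N$. They form a finite $g$-invariant set, which proves (1).

Write $N=N_1+N_2$, where $N_2$ collects the periodic components. For $t$ large, $t\Delta+N_1$ is nef by (1). Then $(t+1)\Delta=(A+t\Delta+N_1)+N_2$ proves (2).

For (3), take a $g$-invariant model $X_0$ of minimal Picard number. By the Hodge index theorem, a non-zero effective divisor supported on periodic curves has negative self-intersection. A periodic curve $D$ with $K_{X_0}\cdot D<0$ is therefore a $(-1)$-curve, and the curves in its orbit are pairwise disjoint. Contracting them contradicts minimality.
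\end{proof}

We denote by $X^\circ\subset X$ the complement of the $g$-periodic curves.

\subsection{Canonical heights}

\begin{thm}[Weil, Northcott, Moriwaki]\label{thm:height-machine}
Let $\KK$ be a finitely generated field. For every projective $\KK$-variety $Y$ there is a linear map $L\mapsto h_L$, from $\Pic(Y)\otimes\bR$ to real functions on $Y(\KK)$ modulo bounded functions, with the following properties.
\begin{enumerate}
\item One has $h_{\varphi^*L}=h_L\circ\varphi+O(1)$ for every $\KK$-morphism $\varphi$.
\item If $L$ is the class of an effective $\bR$-divisor, then $h_L$ is bounded below outside its support.
\item If $L$ is ample, then $\{x\in Y(\KK):h_L(x)\le T\}$ is finite for every $T$. In particular $h_L$ is bounded below.
\end{enumerate}
\end{thm}

In characteristic zero, these are the heights of Moriwaki~\cite{Moriwaki} attached to a big polarization. In positive characteristic, they are the usual heights~\cite{Lang} over the function field of a normal projective variety over a finite field. In that case (3) holds because such a variety carries finitely many effective divisors of bounded degree.

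Assume that $X$, $g$, a basis of $\Pic(X)$ and the periodic curves are defined over a finitely generated field $\KK\subset\kk$. Tate's limit argument (see \cite{CallSilverman}) gives functions on $X(\KK)$
\[
\hh^\pm:=\lim_{n\to+\infty}\lambda^{-n}h_{\theta^\pm}\circ g^{\pm n},\qquad
\hh^\pm=h_{\theta^\pm}+O(1),\qquad \hh^\pm\circ g=\lambda^{\pm1}\hh^\pm.
\]
Over number fields the following lemma is due to Kawaguchi~\cite{Kawaguchi}. Heights were applied to non-elementary groups of automorphisms by Cantat--Dujardin~\cite{CantatDujardin}.

\begin{lem}\label{lem:canonical-heights}
The functions $\hh^+,\hh^-$ are non-negative on $X^\circ(\KK)$, and they are positive at its non-periodic points. The set $X^\circ(\KK)$ contains only finitely many periodic points.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:periodic-curves}(2), the function $\hh^++\hh^-$ has finite sublevel sets in $X^\circ(\KK)$. Its value at $g^nx$ is $\lambda^n\hh^+(x)+\lambda^{-n}\hh^-(x)$. This is bounded below for $n\in\bZ$, so $\hh^\pm(x)\ge0$. If one of the two numbers vanishes, then a half-orbit of $x$ lies in a sublevel set, so $x$ is periodic. At a periodic point both vanish, which gives the last assertion.
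\end{proof}

\subsection{Proof of Theorem~\ref{mainthm:two-automorphisms}}
We first normalize the models. Suppose that a base point $y\in X$ of $X\dashrightarrow X'$ is $g$-periodic. Replace $g$ by a power fixing $y$, and blow up $y$. This decreases $\#(\sB(X)\triangle\sB(X'))$. The new curve is $g$-invariant, so it is not $E$, and the hypotheses still hold. We proceed in the same way on $X'$. After finitely many steps and a last passage to powers, we may assume that:
\begin{itemize}
\item no base point of $X\dashrightarrow X'$ in $X$ is $g$-periodic, and no base point of $X'\dashrightarrow X$ in $X'$ is $g'$-periodic;
\item the $g$-periodic curves of $X$ are $g$-invariant, and the $g'$-periodic curves of $X'$ are $g'$-invariant.
\end{itemize}
Objects attached to $(X',g')$ are denoted with a prime. We fix a finitely generated field $\KK$ over which the models, the maps, the base points and the finitely many divisors chosen below are defined.

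\begin{lem}\label{lem:ping-pong}
There exist an integer $n_0$ and sets $R,R'$ of $\KK$-points of $X\cap X'$ with the following properties.
\begin{enumerate}
\item If $|n|,|m|\ge n_0$, then $h:=g'^{\,m}g^n$ is loxodromic, and $h^{-j}E$ is a curve of $X$ for every $j\ge1$.
\item If $n,m\ge n_0$, then $g'^{\,m}R\subset R'$ and $g^nR'\subset R$.
\item If $x\in X^\circ(\KK)$ is not $g$-periodic, then $g^nx\in R$ for all large $n$. The same holds for $X'^\circ$, $g'$ and $R'$.
\end{enumerate}
\end{lem}
\begin{proof}
Pull back the four classes $\theta^\pm,\theta'^\pm$ to a model $Z$ dominating $X$ and $X'$, and let $\sigma$ be their sum. On $Z$ we have
\[
\theta^\pm\cdot E=0,\qquad \theta'^\pm\cdot E>0,
\]
because $E$ is contracted in $X$ and is not $g'$-periodic. Hence the four classes are pairwise non-proportional. By \S\ref{subsec:loxodromic}, $h$ is loxodromic for $|n|,|m|$ large.

By the Hodge index theorem, the sum of any two distinct classes $\xi,\zeta$ among the four is nef and big. The big cone is open, so there is $0<\delta<1$ such that, for all such pairs,
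\begin{equation}\label{eq:big}
\xi+\zeta-\delta\sigma=A_{\xi\zeta}+N_{\xi\zeta}
\end{equation}
with $A_{\xi\zeta}$ ample and $N_{\xi\zeta}$ effective. Remove from $Z$ the supports of the $N_{\xi\zeta}$, the exceptional curves of $Z\to X$ and $Z\to X'$, and the preimages of the periodic curves of $X$ and $X'$. We obtain an open subset $U$ of $X^\circ\cap X'^\circ$.

By Lemma~\ref{lem:periodic-curves}(1), we can choose $0<\eta\le\delta/4$ such that
\begin{equation}\label{eq:balanced}
\theta^+\cdot D>2\eta\,\theta^-\cdot D,\qquad \theta^-\cdot D>2\eta\,\theta^+\cdot D
\end{equation}
for each of the finitely many non-periodic curves $D\subset X\setminus U$, and likewise on $X'$. We take $n_0$ such that $\lambda^{n_0}$ and $\lambda'^{\,n_0}$ are at least $2/(\delta\eta)$.

\emph{Curves.} Let $Q$ be the set of curves $D\subset X$ with
\[
\theta^-\cdot D>0,\qquad \theta^+\cdot D\le\eta\,\theta^-\cdot D,
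\]
and define $Q'$ in the same way on $X'$. A curve $D\in Q$ is not periodic, so it meets $U$ by \eqref{eq:balanced}. It is therefore a curve of $X'$ as well, and \eqref{eq:big} gives
\[
\theta'^-\cdot D\ \ge\ \delta\,\sigma\cdot D-\theta^+\cdot D\ \ge\ \frac{\delta}{2}\,\sigma\cdot D\ >\ 0.
\]
In particular $\theta'^+\cdot D\le(2/\delta)\,\theta'^-\cdot D$. Since $\theta'^\pm\cdot g'^{\,-m}D=\lambda'^{\,\mp m}\,\theta'^\pm\cdot D$, we get $g'^{\,-m}Q\subset Q'$ for $m\ge n_0$. Symmetrically, $g^{-n}Q'\subset Q$ for $n\ge n_0$. After increasing $n_0$, we also have $g'^{\,-m}E\in Q'$ for $m\ge n_0$. Thus $h^{-j}E\in Q$ for all $j\ge1$. This proves (1) for positive $n,m$. The other signs follow by replacing $g$ or $g'$ with its inverse and increasing $n_0$.

\emph{Points.} For $T>0$, define
\[
R:=\big\{x\in X^\circ(\KK):\ \hh^+(x)\ge T,\ \ \hh^-(x)\le\eta\,\hh^+(x)\big\},
\]
and define $R'$ in the same way on $X'$. Property (3) follows from Lemma~\ref{lem:canonical-heights}.

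Let $D\subset X\setminus U$ be a non-periodic curve. By \eqref{eq:balanced}, the restriction of $\theta^--2\eta\theta^+$ to $D$ is ample. So $\hh^--2\eta\hh^+$ is bounded below on $D(\KK)$, whereas it is at most $-\eta T$ on $R$. Hence $R$ misses $D$ if $T$ is large. It also misses the isolated points of $X\setminus U$ if $T$ is large. We may thus assume that $R\subset U$, and likewise that $R'\subset U$.

On $U(\KK)$, let $\hh_\sigma$ be the sum of the four non-negative functions $\hh^\pm,\hh'^\pm$. By \eqref{eq:big} and Theorem~\ref{thm:height-machine}, there is a constant $\kappa$ such that the sum of any two of them is at least $\delta\hh_\sigma-\kappa$. Take $T\ge4\kappa/\delta$. For $x\in R$, both $\hh^-(x)$ and $\kappa$ are at most $(\delta/4)\hh_\sigma(x)$, so
\[
\hh'^+(x)\ \ge\ \delta\hh_\sigma(x)-\kappa-\hh^-(x)\ \ge\ \frac{\delta}{2}\,\hh_\sigma(x).
\]
It follows that $\hh'^+(x)\ge\delta T/2$ and $\hh'^-(x)\le(2/\delta)\hh'^+(x)$. By the choice of $n_0$, we obtain $g'^{\,m}x\in R'$ for $m\ge n_0$. The other inclusion in (2) is symmetric.
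\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm:two-automorphisms}]
By Lemma~\ref{lem:ping-pong}(1) and Lemma~\ref{lem:obstructions}(2), it suffices to find $n,m$ with $|n|,|m|\ge n_0$ such that each of the valuations
\begin{equation}\label{eq:forward-orbit}
g^nE,\quad g'^{\,m}g^nE,\quad g^ng'^{\,m}g^nE,\quad\cdots
\end{equation}
is centered at a point on both $X$ and $X'$.

Let $I\subset X$ and $I'\subset X'$ be the indeterminacy sets of $X\dashrightarrow X'$ and of its inverse. They are finite and contain no periodic point. After increasing $n_0$, we have $g^nI\cap I=\emptyset$ and $g'^{\,m}I'\cap I'=\emptyset$ whenever $|n|,|m|\ge n_0$.

Call $y\in I$ \emph{transient} if it lies on a $g$-invariant curve which is contracted to a point of $X'$. This curve is unique since $y$ is not periodic. Its image belongs to $I'$, and we call it the \emph{successor} of $y$. We define transient points of $I'$ and their successors symmetrically. Suppose that a valuation $w$ is centered on $X$ at a transient point $y$. Then $g^nw$ is centered at $g^ny$, which lies on the same invariant curve and outside $I$. Hence the center of $g^nw$ on $X'$ is the successor of $y$.

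The center $y_0$ of $E$ on $X$ belongs to $I$. Consider its iterated successors $y_1\in I'$, $y_2\in I$, and so on; they do not depend on $n,m$. If they are all transient, then every valuation in \eqref{eq:forward-orbit} is centered at a point on both models, and we are done.

Otherwise, let $y$ be the first $y_i$ which is not transient. From here on, the roles of $(X,g,n)$ and $(X',g',m)$ are symmetric, so we assume that $y\in I$. It is enough to choose $n,m$ such that
\begin{equation}\label{eq:stay}
g^ny,\quad g'^{\,m}g^ny,\quad g^ng'^{\,m}g^ny,\quad\cdots\quad\text{all lie in } X\cap X'.
\end{equation}
There are three cases.

\emph{Case 1: $y\in X^\circ$.} For $n$ large we have $g^ny\in R$. Then \eqref{eq:stay} follows from Lemma~\ref{lem:ping-pong}(2).

\emph{Case 2: $y$ lies on a $g$-invariant curve $C$, which is a curve of $X'$ and is not $g'$-periodic.} The points $g^ny$ are distinct $\KK$-points of $C$. All but finitely many of them lie in $X\cap X'^\circ$, and by Lemma~\ref{lem:canonical-heights} all but finitely many of those are non-periodic for $g'$. Fix $n\ge n_0$ for which $g^ny$ is such a point. For $m$ large we have $g'^{\,m}g^ny\in R'$, and \eqref{eq:stay} follows again from Lemma~\ref{lem:ping-pong}(2).

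\emph{Case 3: $y$ lies on a $g$-invariant curve $C$, which is a $g'$-invariant curve of $X'$.} Let $\gamma,\gamma'$ be the automorphisms induced by $g,g'$ on the normalization of $C$. Let $\Sigma$ be the finite set of points of the normalization which do not map to a smooth point of $C$ in $X\cap X'$. Since $y$ is not $g$-periodic, it is a smooth point of $C\subset X$, and $\gamma$ has infinite order. If $\gamma'$ has finite order, choose $m\ge n_0$ with $\gamma'^{\,m}=1$, and $n\ge n_0$ so large that $\gamma^{j}y\notin\Sigma$ for all $j\ge n$. If $\gamma'$ has infinite order, apply Lemma~\ref{lem:curve} with $z=y$ and with any $z'$ which is not $\gamma'$-periodic. In both situations \eqref{eq:stay} holds.
\end{proof}

\section{Actions with loxodromic elements}\label{sec:loxodromic}

In this section $G$ satisfies the hypotheses of Theorem~\ref{mainthm:loxodromic}, and we suppose that it is not projectively regularizable. A non-ruled surface has a unique minimal model, which is $\Bir(S)$-invariant. On an irrational ruled surface every birational transformation preserves the ruling, so none is loxodromic. Hence $S$ is rational.

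\subsection{Points below an essential orbit}
Fix a loxodromic element $f\in G$ and an $f$-invariant model $X$. Let $\Omega_1,\cdots,\Omega_s$ be as in \S\ref{subsec:cocycle}, and let $\Omega$ be an essential orbit, given by Lemma~\ref{lem:essential}. Define
\[
\Theta_0:=\{y\in\sP: y\le y'\text{ for some } y'\in\Omega\}.
\]
This set is $G$-invariant and downward closed, and $\Theta_0\cap\sB(X)$ is infinite. Bubble spaces are upward closed, and none of them contains $\Omega$. Therefore:
\begin{equation}\label{eq:base-point}
\text{for each } y\in\Theta_0 \text{ and each model } Y,\text{ there is } u\in G \text{ with } y\notin\sB(uY).
\end{equation}

\begin{lem}\label{lem:all-periodic}
Let $g\in G$ be loxodromic and let $Y$ be a $g$-invariant model. Then every point of $\Theta_0\cap\sB(Y)$ is $g$-periodic.
\end{lem}
\begin{proof}
Let $y$ be such a point, and let $Y_0$ be the $g$-invariant model of Lemma~\ref{lem:periodic-curves}(3). By \eqref{eq:base-point} there is $u\in G$ such that $y$ is a base point of $Y\dashrightarrow Y':=uY_0$. The element $g':=ugu^{-1}$ is an automorphism of $Y'$.

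Let $Z\to Y$ be the blow-up of all the base points, and let $\varphi:Z\to Y'$ be the induced morphism. Choose a maximal base point $y^*\ge y$. Its exceptional curve $E$ is a $(-1)$-curve of $Z$. If $\varphi$ contracted $E$, it would factor through the blow-down of $E$, and $y^*$ would not be a base point. So $E$ is a curve of $Y'$. Since $K_Z-\varphi^*K_{Y'}$ is effective and $\varphi$-exceptional,
\[
K_{Y'}\cdot\varphi(E)\le K_Z\cdot E=-1.
\]
By the choice of $Y_0$, the curve $E$ is not $g'$-periodic.

Every loxodromic element of $G$ is projectively regularizable, so Theorem~\ref{mainthm:two-automorphisms} forces $E$ to be $g$-periodic. A power of $g$ which fixes $E$ fixes each of its successive centers over $Y$, and $y$ is one of them.
\end{proof}

\begin{lem}\label{lem:not-dense}
The set $\Theta_0\cap X$ is not Zariski dense in $X$.
\end{lem}
\begin{proof}
Write $\Omega=Gy_0$, where $y_0$ is a point of a model $Y$. Choose a finitely generated field $\KK$ over which $X$, $Y$, $y_0$, the map $Y\dashrightarrow X$ and generators of $G$ are defined. Take it large enough for Lemma~\ref{lem:canonical-heights} to apply to $f$.

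Let $x\in X$ satisfy $x\le uy_0$ with $u\in G$. The composition of $Y\dashrightarrow X$ with $u$ is defined over $\KK$, is regular at $y_0$, and sends $y_0$ to $x$. Hence $\Theta_0\cap X\subset X(\KK)$. By Lemmas~\ref{lem:all-periodic} and~\ref{lem:canonical-heights}, only finitely many points of $\Theta_0\cap X$ lie outside the $f$-periodic curves.
\end{proof}

\begin{lem}\label{lem:bounded-depth}
Every chain in $\Theta_0\cap\sB(X)$ has at most $s$ elements.
\end{lem}
\begin{proof}
By \eqref{eq:base-point}, each point of $\Theta_0\cap\sB(X)$ belongs to $c(u)$ for some $u\in G$. By \eqref{eq:finitely-many-orbits}, it lies in one of the $s$ orbits $\Omega_i$. A longer chain would thus contain two points $y<ay$ with $a\in G$.

By Lemma~\ref{lem:all-periodic}, some positive power $f_1$ of $f$ fixes $y$. By Lemma~\ref{lem:make-loxodromic}, $h:=bf_1^n$ is loxodromic for some $b\in\{a,a^2\}$ and some $n$. But $hy=by>y$, so $h$ is not projectively regularizable by Lemma~\ref{lem:obstructions}(1). This contradicts the hypothesis on $G$.
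\end{proof}

\subsection{An invariant curve}

\begin{lem}\label{lem:invariant-curve}
There exist a model $X_1$ and a curve $C\subset X_1$ which contains infinitely many points of $\Theta_0$ and whose $G$-orbit in $\sV$ is finite.
\end{lem}
\begin{proof}
We define $G$-invariant sets $\sD_i\subset\sV$ and $\Theta_i\subset\sP$ by induction. Let $\sD_i$ be the set of curves containing infinitely many points of $\Theta_i$. This condition does not depend on the model carrying the curve, because two such models share all but finitely many of its points. Let $\Theta_{i+1}$ be the set of points dominated by the valuation ring of some element of $\sD_i$. Each $\Theta_i$ is downward closed.

Let $y\in\Theta_{i+1}$ be dominated by $w\in\sD_i$. There is a morphism of models contracting the curve $w$ to $y$, and some point $y'$ of this curve belongs to $\Theta_i$. Then $y<y'$. It follows that $\Theta_{i+1}\subset\Theta_i$, and that every point of $\Theta_i$ is the smallest element of a chain of $i+1$ points of $\Theta_0$. By Lemma~\ref{lem:bounded-depth}, the set $\Theta_s\cap\sB(X)$ is empty.

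Let $i$ be the largest index for which $\Theta_i\cap\sB(X)$ is infinite. The depth over $X$ is bounded on this set, again by Lemma~\ref{lem:bounded-depth}. Let $j$ be the least depth attained by infinitely many of its points. Blowing up its finitely many points of depth less than $j$, we obtain a model $X_1\to X$ for which $\Theta_i\cap X_1$ is infinite.

By Lemma~\ref{lem:not-dense}, the set $\Theta_i\cap X_1$ is not Zariski dense. Hence the curves of $X_1$ which belong to $\sD_i$ form a finite non-empty set. Any other element of $\sD_i$ is the exceptional curve of the blow-up of a point of $\sB(X_1)$. That point belongs to $\Theta_{i+1}\cap\sB(X)$, which is finite. Thus the $G$-invariant set $\sD_i$ is finite, and we take for $C$ a curve of $X_1$ belonging to it.
\end{proof}

\subsection{Proof of Theorem~\ref{mainthm:loxodromic}}
\begin{proof}
Let $C\subset X_1$ be given by Lemma~\ref{lem:invariant-curve}. Its stabilizer $G_0$ has finite index in $G$ and acts on the normalization $\widetilde C$.

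We claim that the image of $G_0$ in $\Aut(\widetilde C)$ is infinite. Otherwise the kernel $G_1$ of this action has finite index in $G$, and so it is finitely generated. Each generator of $G_1$ fixes all but finitely many points of $C$, viewed as elements of $\sP$. Hence $G_1$ fixes some $y\in\Theta_0\cap C$. Choose $y'\in\Omega$ with $y'\ge y$. Then $G_1y'\subset\sB(X_1)$. Since $\Omega$ is a finite union of translates of $G_1y'$, the set $\Omega\setminus\sB(X_1)$ is finite. This contradicts the fact that $\Omega$ is essential, and proves the claim.

So some $a\in G_0$ has infinite order on $\widetilde C$. There is also a loxodromic element $g\in G_0$ with this property. Indeed, $G_0$ contains a positive power $f_1$ of $f$. If $f_1$ has infinite order on $\widetilde C$, take $g=f_1$. Otherwise we may assume that $f_1$ acts trivially on $\widetilde C$, and we take $g=bf_1^n$ as in Lemma~\ref{lem:make-loxodromic}.

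By hypothesis $g$ preserves a model $Y$. The successive centers of $C$ over $Y$ are $g$-invariant, so after blowing them up we may assume that $C$ is a curve of $Y$. By Lemma~\ref{lem:all-periodic}, this curve contains infinitely many $g$-periodic points. This is impossible, because $g$ has infinite order on $\widetilde C$.
\end{proof}

\section{Actions on ruled surfaces}\label{sec:ruled}

\subsection{The Jonqui\`eres case}
For $C=\bP^1$, the next proposition follows from \cite{LPU}. Our proof uses the decomposition along the fibers which underlies the Jonqui\`eres complex of \cite{LPU}; compare \cite[\S~5]{Zhao}.

\begin{prop}\label{prop:ruled}
Theorem~\ref{mainthm:regularization} holds if $S=C\times\bP^1$ for a smooth projective curve $C$, and $G$ preserves the ruling $\pi:S\to C$.
\end{prop}
\begin{proof}
We use the notation of \S\ref{subsec:cocycle} with $X=S$. The map $\pi$ is regular on every model $gX$, so it induces equivariant maps $\pi:\Omega_i\to C$. By Theorem~\ref{thm:bounded}, it suffices to bound each $\#c_i$.

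If $\pi(\Omega_i)$ is infinite, apply Proposition~\ref{prop:over-a-curve} to $B=\Omega_i\cap\sB(X)$. Its hypothesis holds with $B_g=\Omega_i\cap\sB(Y_g)$, where $Y_g$ is a $g$-invariant model. So $\Omega_i$ is not essential and $\#c_i$ is bounded.

If $\pi(\Omega_i)$ is finite, let $G_1$ be the finite-index subgroup fixing it pointwise, and let $z\in\pi(\Omega_i)$. The group $G_1$ acts, through semilinear maps, on the Bruhat--Tits tree of $\PGL(2,\kk(C))$ for the valuation at $z$. The $\bP^1$-bundle $X$ defines a vertex $o$ of this tree. Let $g\in G_1$ and $d=d(o,go)$. In suitable trivializations near $z$, the map $X\dashrightarrow gX$ multiplies the fiber coordinate by the $d$-th power of a uniformizer. Hence $c(g)$ has exactly $2d$ points over $z$.

Consequently each element of $G_1$ has bounded orbits in the tree. As $G_1$ is finitely generated, it has bounded orbits by \cite[\S~I.6.5]{Serre}. Summing over the finitely many points $z$, we see that $\#c_i$ is bounded on $G_1$. By the cocycle relation it is bounded on $G$.
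\end{proof}

\subsection{Proof of Theorem~\ref{mainthm:regularization}}
\begin{proof}
If $S$ is not ruled, then $G$ preserves its minimal model. If $S$ is ruled and irrational, then $G$ preserves the ruling and Proposition~\ref{prop:ruled} applies. So let $S=\bP^2$. By Theorem~\ref{mainthm:loxodromic}, we may assume that $G$ has no loxodromic element.

Suppose first that the sequence $(\deg g^n)_n$ is bounded for every $g\in G$. Then the degree is bounded on $G$, by the main theorem of \cite{LPU}. A map of degree $d$ has at most $3(d-1)$ base points by Noether's equalities, so Theorem~\ref{thm:bounded} applies.

Otherwise some $g\in G$ acts on $\bH$ as a parabolic isometry. By the theorems of Gizatullin and Diller--Favre, its unique fixed point in $\partial\bH$ is the class of a fibration by curves of arithmetic genus zero or one; see \cite{DillerFavre} and \cite{BlancCantat,CantatSurvey}. Since $G$ has no loxodromic element, it fixes this point, and thus it preserves the fibration. In genus zero we apply Proposition~\ref{prop:ruled}. In genus one the relatively minimal model of the fibration is unique, so $G$ preserves it.
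\end{proof}

\begin{rem}
Finite generation cannot be dropped. The maps $(x,y)\mapsto(x,y+P(x))$, with $P\in\kk[x]$, form a group, and each of them is an automorphism of some Hirzebruch surface. Such a map has $2\deg P-1$ base points over $\bP^2$ when $\deg P\ge2$. By Theorem~\ref{thm:bounded}, the group is not projectively regularizable.
\end{rem}

\end{document}
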